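\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\cut}{\operatorname{cut}}
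\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Multifractal rigidity of typical H\"older potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the multifractal entropy spectrum is a complete invariant of typical, sufficiently regular H\"older potentials on transitive two-sided shifts of finite type. If two such potentials have the same spectrum, then the two shifts are conjugate, up to time reversal, by a map that identifies the potentials up to a coboundary. Here typical means inside an open dense set and outside a shy set.

For every H\"older exponent, we also show that the potentials in an open dense set have no nontrivial isospectral deformations. Finally, rigidity fails if a loss of regularity is allowed: every H\"older potential that is not cohomologous to a locally constant one shares its spectrum with a continuum of inequivalent H\"older potentials.
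\end{abstract}

\tableofcontents

\section{Introduction}

Multifractal analysis attaches a concave function to a potential. Two inverse problems follow: which functions occur, and how much of the system and the potential can be recovered from one of them. This paper concerns the second.

Throughout, an \emph{SFT} is a transitive two-sided shift of finite type $(X,\sigma)$ with positive entropy. The \emph{entropy spectrum} of $\varphi\in C(X)$ is
$$
E_\varphi(\alpha):=\htop\Bigl(\sigma,\Bigl\{x\in X:\lim_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\varphi(\sigma^kx)=\alpha\Bigr\}\Bigr),
$$
defined on the compact interval where the level set is nonempty. It is continuous and concave, and the topological pressure satisfies
$$
P(t\varphi)=\max_\alpha\bigl(E_\varphi(\alpha)+t\alpha\bigr);
$$
see \cite[Sections 2 and 5]{HLT}. By Legendre--Fenchel duality, the spectrum and the pressure function $t\mapsto P(t\varphi)$ determine each other.

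Following work of Kucherenko and Quas \cite{KQ}, Hou, Lin and Tian \cite{HLT} solved the first problem for continuous potentials. Every nonnegative continuous concave function on a nondegenerate compact interval, with maximum $\htop(X)$ attained at a single point, is the spectrum of arbitrarily many non-cohomologous potentials on $X$. The spectrum of a continuous potential therefore says nothing about the shift beyond its entropy.

For H\"older potentials, the second problem is the \emph{multifractal rigidity} problem of Barreira, Pesin and Schmeling \cite{BPS}. Pollicott and Weiss \cite{PW} asked it for the pressure function:
\begin{quote}\itshape
Is a H\"older potential determined by its entropy spectrum, up to the natural symmetries?
\end{quote}
The positive answers known to us concern finite-dimensional families. These include piecewise linear models \cite{BPS,N17} and typical potentials of a fixed finite range, for which deformation rigidity is also known \cite{PW}. Counterexamples appear in \cite{PW,BS,N16,KQA}. We treat the full infinite-dimensional H\"older spaces, and we do not assume that the shift is known in advance.

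\begin{definition}
A \emph{flip conjugacy} is a homeomorphism $\pi:Y\to X$ with $\pi\sigma=\sigma\pi$ or $\pi\sigma=\sigma^{-1}\pi$. Two potentials are \emph{cohomologous} if their difference is $u-u\circ\sigma$ with $u$ continuous; no additive constant is allowed. Potentials $\varphi$ on $X$ and $\psi$ on $Y$ are \emph{equivalent} if $\psi$ is cohomologous to $\varphi\circ\pi$ for some flip conjugacy $\pi$.
\end{definition}

To measure regularity, put $h=\htop(X)$ and use the metric
$$
d(x,y)=\exp\bigl(-2h\min\{|i|:x_i\ne y_i\}\bigr),
$$
in which $X$ has Hausdorff dimension one. For $r>0$, let $C^r(X)$ be the Banach space of $r$-H\"older functions. Since $d$ is an ultrametric, all exponents are meaningful: $C^r(X)$ is the Lipschitz space of the standard symbolic metric $d^r$.

A potential $\varphi\in C^r(X)$ is \emph{locked} at a periodic orbit $O$ if the invariant probability on $O$ is a maximizing measure for every potential in a $C^r$ neighborhood of $\varphi$. By Contreras's theorem \cite{C}, the locked potentials form an open dense set $\cU^r(X)$. A Borel set $\cN\subset C^r(X)$ is \emph{shy} if some compactly supported Borel probability measure vanishes on all translates of $\cN$. Its complement is then dense, and is called \emph{prevalent} \cite{HSY}.

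\subsection{Rigidity of typical potentials}

\begin{theoremalph}\label{thm:A}
Let $r>8$. For every SFT $X$ there is a shy set $\cN^r(X)\subset C^r(X)$ such that the sets $\cG^r(X):=\cU^r(X)\setminus\cN^r(X)$ have the following property. For any SFTs $X,Y$ and any $\varphi\in\cG^r(X)$ and $\psi\in\cG^r(Y)$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $E_\varphi=E_\psi$;
\item $P(t\varphi)=P(t\psi)$ for every $t\in\R$;
\item $\varphi$ and $\psi$ are equivalent.
\end{enumerate}
\end{theoremalph}

The set $\cG^r(X)$ is dense and is given by explicit Diophantine conditions; see Definition~\ref{def:typical}. Hao, Koval and Li \cite{HKL} recently proved that locking is prevalent among Lipschitz potentials for standard metrics on shifts of finite type. Wherever their theorem applies, $\cG^r(X)$ is therefore prevalent. Our proofs do not use their result.

Theorem~\ref{thm:A} compares two typical potentials. Some condition on $\psi$ is needed, because lifting $\varphi$ through a finite-to-one factor map does not change its spectrum. We do not classify the non-typical potentials with a given spectrum, and we do not claim that the exponent $8$ is optimal.

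The \emph{local entropy spectrum} of a measure $\mu$ is defined like $E_\varphi$, using the level sets of $\lim_n-\frac1n\log\mu[x_0\cdots x_{n-1}]$.

\begin{corollaryalph}\label{cor:B}
Let $r>8$, $\varphi\in\cG^r(X)$ and $\psi\in\cG^r(Y)$. If the Gibbs measures $\mu_\varphi$ and $\mu_\psi$ have the same local entropy spectrum, then $\pi_*\mu_\psi=\mu_\varphi$ for some flip conjugacy $\pi:Y\to X$.
\end{corollaryalph}

\subsection{Deformation rigidity for every exponent}

For deformations, no Diophantine condition and no lower bound on $r$ is required.

\begin{theoremalph}\label{thm:C}
Let $r>0$, and let $(\varphi_s)_{s\in[0,1]}$ be a continuous path in $C^r(X)$ with $\varphi_0\in\cU^r(X)$. If $E_{\varphi_s}$ is independent of $s$, then every $\varphi_s$ is cohomologous to $\varphi_0$.
\end{theoremalph}

\subsection{Non-rigidity with loss of regularity}

Pollicott and Weiss \cite{PW} gave an uncountable isospectral family of H\"older potentials. We show that every potential of infinite range has such a family.

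\begin{theoremalph}\label{thm:D}
Let $r>0$, and suppose that $\varphi\in C^r(X)$ is not cohomologous to a locally constant function. Then $C^{r/30}(X)$ contains a continuum of pairwise inequivalent potentials with entropy spectrum $E_\varphi$.
\end{theoremalph}

This applies to every element of $\cG^r(X)$. In particular, a typical potential is never rigid in the union of all H\"older spaces.

\subsection*{Ideas of the proofs}

At low temperature, a locked potential describes a dilute gas of orbits homoclinic to its maximizing orbit. We show that the pressure is, to all exponential orders, the Laplace transform of a distribution carried by the countable semigroup generated by the homoclinic actions. This gives Theorem~\ref{thm:C}. For two typical isospectral potentials, it gives a bijection between their homoclinic orbits.

The mass of this distribution near twice the action of an orbit reveals the length of the orbit. So the bijection almost preserves lengths. H\"older regularity makes certain alternating sums of four actions very small, and a Diophantine inequality turns this smallness into exact identities between word counts. We obtain a bijection of periodic orbits under which the counts of words of length $k$ on one side depend only on the counts of words of length about $\lambda k$ on the other, with $\lambda<2$. A combinatorial theorem shows that every such bijection comes from a flip conjugacy.

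Several ingredients have precedents. Leplaideur and Mengue \cite{LM} identified the leading exponential rate of the pressure at low temperature. Our coefficients are those of the Mayer series of a gas of hard rods; compare \cite{J}. The random perturbations are modeled on those of Bochi and Zhang \cite{BZ}. Drach and Kaloshin \cite{DK} used a separation condition on periodic data to recover a marking locally for expanding circle maps. The bijections in Section~\ref{sec:comb} induce isomorphisms of the ordered cohomology groups studied by Boyle and Handelman \cite{BH}. Theorem~\ref{thm:D} uses the marker method of \cite{H}.

\subsection*{Structure of the paper}

Section~\ref{sec:prelim} introduces word counts and homoclinic actions. Section~\ref{sec:comb} proves the combinatorial theorem. Section~\ref{sec:low} establishes the low temperature expansion and Theorem~\ref{thm:C}. Section~\ref{sec:typical} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:B}, and Section~\ref{sec:non} proves Theorem~\ref{thm:D}.

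\section{Word counts and homoclinic actions}\label{sec:prelim}

\subsection{Symbolic preliminaries}

Conjugacies preserve the spaces $C^r$, so we may present $X$ as the edge shift of a strongly connected graph. Words are then finite paths. The letter $C$ denotes constants that may change from line to line.

Let $\cP(X)$ be the set of periodic orbits and $|x|$ the period of $x\in\cP(X)$. Write $\la f,x\ra$ for the sum of $f$ over $x$, and $N_u(x)$ for the number of occurrences of the word $u$ per period. Extend these linearly to the free abelian group $\Z\cP(X)$. A closed path that runs $j$ times around $x$ is identified with $jx$. We write
$$
c\equiv_kc'\quad\text{if}\quad N_u(c)=N_u(c')\text{ whenever }|u|\le k.
$$
Two elementary identities will be used repeatedly.
\begin{itemize}
\item[(S1)] If $\gamma,\gamma'$ are closed paths and $\gamma^\infty,\gamma'^\infty$ begin with the same word of length $k$, then $\gamma\gamma'\equiv_k\gamma+\gamma'$.
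\item[(S2)] If $\gamma_{ij}=UA_iVB_j$ are closed paths with $|U|,|V|\ge k$, then $\gamma_{11}+\gamma_{22}\equiv_k\gamma_{12}+\gamma_{21}$.
\end{itemize}
We also use Liv\v sic's theorem \cite{PP}: two H\"older potentials with the same sum over every periodic orbit are cohomologous.

Put $\theta=e^{-rh}$. A function has \emph{range $k$} if it depends on $k$ consecutive coordinates. Taking successive locally constant approximations, we can write every $\varphi\in C^r(X)$, linearly in $\varphi$, as
\begin{equation}\label{eq:decomp}
\varphi=\sum_{k\ge1}\varphi_k,\qquad \|\varphi_k\|_\infty\le C\|\varphi\|_{C^r}\theta^k,
\end{equation}
where $\varphi_k$ has range $k$ and its window is centered at the origin, up to rounding. Conversely, such a series with $\|\varphi_k\|_\infty\le\eps\theta^k$ has $C^r$ norm at most $C\eps$.

\subsection{Homoclinic words}

Fix $O\in\cP(X)$, of period $p$. In a higher block presentation, $O$ is a cycle without repeated vertices. Fix such a presentation and a vertex $o$ of $O$.

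An edge outside $O$ is a \emph{defect}, and a word containing one is \emph{defective}. The number of defects is denoted by $\delta$. A closed path at $o$ is a concatenation of first return loops, which we call \emph{letters}. The letter running around $O$ is denoted by $\zero$; all other letters are defective.

Let $\cH=\cH(X)$ be the set of closed paths at $o$ whose first and last letters are not $\zero$. Each $w\in\cH$ represents the homoclinic orbit $\zero^\infty w\zero^\infty$. For defective $u$, let $N_u(w)$ be the number of occurrences of $u$ in this orbit.

Let $\cM\subset\Z\cH$ be the free commutative semigroup on $\cH$. For $R\ge1$, let $\cH_R$ consist of the words in $\cH$ not containing $\zero^R$, and let $\cM_R$ be the semigroup they generate. Deleting all maximal blocks $\zero^j$ with $j\ge R$, and adding the remaining pieces, defines a homomorphism $\cut_R:\cM\to\cM_R$. For $w\in\cH_R$ and $m\in\cM$,
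\begin{equation}\label{eq:mult}
N_{\zero^Rw\zero^R}(m)\ \text{ is the multiplicity of $w$ in }\cut_Rm.
\end{equation}
Hence the functions $N_u$ separate the elements of $\cM$.

A word of $\cH_R$ is determined by its defects and the distances between consecutive ones, which are at most $CR$. Consequently,
\begin{equation}\label{eq:count}
\begin{gathered}
|w|\le CR\,\delta(w)\quad\text{for }w\in\cH_R,\\
\#\{\text{ordered tuples from $\cH_R$ with $j$ defects in total}\}\le(CR)^j.
\end{gathered}
\end{equation}

Give $\cM$ the coarsest topology in which all the maps $\cut_R$ are locally constant. Every $w\in\cH$ is isolated. The sets $\{\delta\le j\}$ are open and compact. Indeed, only finitely many letters have at most $j$ defects, so along a subsequence the defective letters are fixed and each block of $\zero$'s has constant length or length tending to infinity.

\subsection{Actions}

Put $\beta_f=\la f,O\ra/p$. If $f$ has range $k$ and $\gamma$ is a closed path, then
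\begin{equation}\label{eq:basic}
|\la f-\beta_f,\gamma\ra|\le Ck\,\delta(\gamma)\|f\|_\infty.
\end{equation}
Indeed, at most $k\delta(\gamma)$ windows contain a defect, and among the others each full turn around $O$ contributes zero. Define the \emph{action} of $w\in\cH$ by
$$
a_f(w):=-\lim_{n\to\infty}\la f-\beta_f,w\zero^n\ra,
$$
and extend it linearly to $\Z\cH$. For $f$ of range $k$, the sequence is constant once $pn\ge k$. By \eqref{eq:decomp} and \eqref{eq:basic}, the limit exists for $\varphi\in C^r(X)$, the functional $\varphi\mapsto a_\varphi(w)$ is continuous, and $a_\varphi=\sum_ka_{\varphi_k}$.

Fix connecting paths from $o$ to each vertex and from each vertex to $o$, running along $O$ when the vertex is on $O$. Complete a word $M$ to a closed path at $o$ with these connectors, and remove the initial and final $\zero$'s. Denote the result by $[M]\in\cH\cup\{0\}$, where $0$ means that nothing remains.

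For $m\in\cM$, and for closed paths $\gamma$ at $o$ ending in $\zero^R$, we have
\begin{align}
|a_\varphi(m)-a_\varphi(\cut_Rm)|&\le CR\theta^{pR}\delta(m),\label{eq:cut}\\
|\la\varphi-\beta_\varphi,\gamma\ra+a_\varphi(\cut_R[\gamma])|&\le CR\theta^{pR}\delta(\gamma).\label{eq:cut2}
\end{align}
In both cases the terms $\varphi_k$ with $k\le pR$ contribute zero by (S1), and \eqref{eq:basic} bounds the others.

For a word $M=eM'e'$, with first and last edges $e,e'$ and $|M|\ge3$, put
$$
c(M):=[eM'e']+[M']-[eM']-[M'e'].
$$
By (S2), $a_f(c(M))=0$ if $f$ has range at most $|M'|$. Hence
\begin{equation}\label{eq:rect}
|a_\varphi(c(M))|\le C|M|^2\theta^{|M|}.
\end{equation}

\begin{lemma}\label{lem:tel}
Let $n\ge2$, and let $A:\Z\cH\to\R$ be a homomorphism with $A(c(M))=0$ whenever $|M|>n$. Then $A$ is a linear combination of the $N_u$ with $u$ defective and $|u|=n$. If $A$ is integer valued, the coefficients are integers.
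\end{lemma}

\begin{proof}
Let $M^-$ be $M$ without its last edge, and put $G(M)=A([M]-[M^-])$. If $|M|>n$, deleting the first edge of $M$ does not change $G(M)$. Also $G(u)=0$ when $u$ is not defective. Summing over the prefixes of $\zero^nw\zero^n$ gives $A(w)=\sum_{|u|=n}G(u)N_u(w)$.
\end{proof}

Periodic data are limits of homoclinic data. If the closed path $\gamma$ represents $x\ne O$ and $u$ is defective, then, as $i\to\infty$,
\begin{equation}\label{eq:wind}
N_u([\gamma^i])=iN_u(x)+O(1),\qquad
a_\varphi([\gamma^i])=-i\la\varphi-\beta_\varphi,x\ra+O(1).
\end{equation}
By Liv\v sic's theorem, $\beta_\varphi$ and $a_\varphi$ therefore determine $\varphi$ up to cohomology.

\subsection{Locked potentials}

Contreras \cite[Theorem A and its proof]{C} showed that, for an expanding map, the Lipschitz functions locked at a periodic orbit are dense. This applies to the one-sided shift with metric $\theta^{\min\{i:x_i\ne y_i\}}$. Translating the windows in \eqref{eq:decomp} gives bounded linear maps in both directions between its Lipschitz space and $C^r(X)$. These maps preserve integrals against invariant measures, so both density and prevalence of locking transfer to $C^r(X)$.

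If $\varphi$ is locked at $O$, then $O$ remains maximizing when we add a small multiple of the indicator of $\{x_0\text{ is a defect}\}$. Thus, for some $\kappa>0$,
\begin{equation}\label{eq:lock}
a_\varphi(m)\ge\kappa\,\delta(m)\qquad\text{for every }m\in\cM.
\end{equation}
By \eqref{eq:cut} and \eqref{eq:lock}, the map $a_\varphi:\cM\to\R$ is continuous and proper. Its image
$$
S_\varphi:=a_\varphi(\cM)
$$
is a closed countable subsemigroup of $[\kappa,\infty)$.

\section{Conjugacies from local bijections of periodic orbits}\label{sec:comb}

This section contains the combinatorial part of the argument. No potential appears in it.

\begin{definition}
Let $\lambda\ge1$. A bijection $\Theta:\cP(Y)\to\cP(X)$ is \emph{$\lambda$-local} if it preserves periods and there is $C\ge0$ such that, with $k^+:=\lceil\lambda k+C\rceil$,
$$
c\equiv_{k^+}0\ \Longrightarrow\ \Theta c\equiv_k0
\qquad\text{for all $k\ge1$ and $c\in\Z\cP(Y)$},
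$$
and the same holds for $\Theta^{-1}$.
\end{definition}

\begin{theorem}\label{thm:comb}
If $\lambda<2$, every $\lambda$-local bijection is induced by a flip conjugacy.
\end{theorem}

Fix such a $\Theta$. We first construct block maps on subshifts that avoid a given periodic orbit, and then glue them together.

\subsection{Runs}

Let $Q$ be a periodic orbit of period $q$. A \emph{$Q$-run} is a word occurring in $Q$. Two $Q$-runs that overlap in $q$ symbols form a single run. Runs of two different orbits have bounded overlap.

For $K\ge q$, let $\rho^Q_K$ be the sum of the $N_u$ over the $Q$-runs $u$ of length $K$, minus the same sum for length $K+1$. It vanishes on $Q$. On any other orbit it counts the maximal $Q$-runs of length at least $K$ per period.

\begin{lemma}\label{lem:runs}
Let $Q\in\cP(Y)$, $Q'=\Theta Q$ and $K\ge q$.
\begin{enumerate}[label=(\roman*)]
\item If two periodic orbits share a word of length $(K+1)^+$, their images share a word of length $K$. This holds for both $\Theta$ and $\Theta^{-1}$.
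\item With $K'=(K+1)^++q$, every closed path $y$ satisfies $\rho^{Q'}_{K'}(\Theta y)\le\rho^Q_K(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (S1), the sum of the two orbits is $\equiv_{(K+1)^+}$ a single closed path. So the sum of their images is $\equiv_{K+1}$ a single closed path. Consider the graph whose vertices and edges are the words of length $K$ and $K+1$. The union of the two image orbits is connected in this graph, so they share a vertex.

(ii) We may assume that $y$ is an orbit other than $Q$. Suppose that $\Theta y$ has $j\ge1$ maximal $Q'$-runs of length at least $K'$. Each contains a fixed $Q'$-run $u$ of length $(K+1)^+$. Cutting at one occurrence of $u$ in each run gives
$$
\Theta y\equiv_{(K+1)^+}\gamma_1+\dots+\gamma_j,
$$
where each $\gamma_i^\infty$ begins with $u$ and no $\gamma_i$ is a multiple of $Q'$. By (i), $\rho^Q_K(\Theta^{-1}\gamma_i)\ge1$. Since $y\equiv_{K+1}\sum_i\Theta^{-1}\gamma_i$, we get $\rho^Q_K(y)\ge j$.
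\end{proof}

\subsection{Block maps away from long runs}

Let $Y(Q,K)$ be the set of points of $Y$ with no $Q$-run of length $K$.

\begin{proposition}\label{prop:block}
There is an integer $C_1$, depending only on $\lambda$, with the following property. For every $Q\in\cP(Y)$ and all sufficiently large $K$, there is $F:Y(Q,K)\to X$ such that:
\begin{enumerate}[label=(\roman*)]
\item $F\sigma=\sigma F$ or $F\sigma=\sigma^{-1}F$;
\item $F(y)_0$ depends only on $y_{[-C_1K,C_1K]}$;
\item $F$ maps each periodic orbit $y\subset Y(Q,K)$ onto $\Theta y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $K$ larger than all constants that depend on $Y$, $\Theta$ and $Q$. The constants implicit in $O(K)$ are then absolute. Put
$$
Q'=\Theta Q,\qquad K'=(3K+1)^++q,\qquad m(j)=(K'+j)^+=\lambda j+O(K).
$$
Represent $Q$ by a closed path $\mathbf q$ at a vertex $o$. Winding around another periodic orbit gives a closed path $Z$ at $o$ with $m(1)\le|Z|=O(K)$, whose $Q$-runs have length bounded independently of $K$.

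Let $\cB$ be the set of closed paths at $o$ that begin and end with $Z$ and have no $Q$-run of length $2K$. It is closed under concatenation. For $B\in\cB$, put $y_n(B)=\mathbf q^nB$, where always $qn\ge m(1)$.

We have $\rho^Q_{3K}(B)=0$ and $\rho^Q_{3K}(y_n(B))=1$. By Lemma~\ref{lem:runs}, $\Theta B$ has no $Q'$-run of length $K'$, whereas $\Theta y_n(B)$ has exactly one maximal $Q'$-run of length at least $K'$. Call it the \emph{long run}. Let $I_j(B)$ consist of its last $K'$ symbols and the $j$ symbols after them. Let $J_j(B)$ consist of its first $K'$ symbols and the $j$ symbols before them.

These data can be read from word counts. Consider the words of length $K'+j$ whose first $K'$ symbols form a $Q'$-run and whose first $K'+1$ symbols do not. Among them, $I_j(B)$ has count one in $\Theta y_n(B)$ and all others have count zero. All of them have count zero in $Q'$ and in $\Theta B$. The word $J_j(B)$ is recognized in the same way. The length of the long run is $K'-1$ plus the number of occurrences of $Q'$-runs of length $K'$.

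If $qn\ge m$, then $y_{n+1}(B)\equiv_my_n(B)+Q$. If, moreover, $B,\tilde B\in\cB$ have the same prefix and the same suffix of length $m$, then
$$
y_n(B)+\tilde B\equiv_my_n(\tilde B)+B.
$$
Applying $\Theta$ gives two conclusions.
\begin{itemize}
\item For $qn\ge m(j)$, the words $I_j(B)$ and $J_j(B)$ are independent of $n$. If $|B|\ge m(j)$, they depend only on the prefix and suffix of $B$ of length $m(j)$.
\item The long run has length $qn-s$, with $s$ independent of $n$ and $B$.
\end{itemize}
The long run is shorter than the period plus $q$. Taking $B=Z$ and $n$ minimal therefore gives $s=O(K)$. For $|B|>|s|$ and large $n$, the orbit $\Theta y_n(B)$ thus consists of the long run followed by a word $\omega(B)$ that is independent of $n$, and
\begin{equation}\label{eq:omega}
|\omega(B)|=|B|+s.
\end{equation}

Say that $I_j$ is of \emph{left type} if, for $|B|\ge m(j)$, it depends only on the prefix of length $m(j)$. Define \emph{right type} using the suffix, and use the same terms for $J_j$.

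\medskip\noindent
{\it Claim 1.} Either all $I_j$ are of left type or all are of right type. The same holds for the $J_j$.

\begin{proof}[Proof of Claim 1]
Fix $j$, and $i$ with $|Z^i|\ge m(j)$. For $B,\tilde B\in\cB$ of length at least $m(j)$, put $\Phi(B,\tilde B)=I_j(BZ^i\tilde B)$. This depends only on the prefix of $B$ and the suffix of $\tilde B$, and $\Phi(B,B)=I_j(B)$. By (S2) and locality, we have an equality of multisets
$$
\{\Phi(B_1,B_3),\Phi(B_2,B_4)\}=\{\Phi(B_1,B_4),\Phi(B_2,B_3)\}.
$$
Regard $\Phi$ as a matrix. The identity shows that if two rows differ in some column, then both rows are constant. Hence either all rows are equal or all rows are constant. So $I_j$ has one of the two types.

One type, say left, occurs for infinitely many indices. Let $I_j$ be of right type. Choose $j'\ge j$ with $I_{j'}$ of left type, and $B_0\in\cB$ with $|B_0|\ge m(j')$. Then $I_j(B)=I_j(B_0B)$ is a prefix of $I_{j'}(B_0B)=I_{j'}(B_0)$. So $I_j$ is constant, and is also of left type. The proof for $J_j$ is the same.
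\end{proof}

\noindent
{\it Claim 2.} The families $(I_j)$ and $(J_j)$ have opposite types.

\begin{proof}[Proof of Claim 2]
Suppose that both are of left type; the other case is symmetric. Choose distinct $B_1,B_2\in\cB$ of equal length, and put $j=\lceil|\omega(Z^iB_1)|/2\rceil$. Since $\lambda<2$, we have $m(j)\le|Z^i|$ for large $i$. So $I_j$ and $J_j$ take the same values on $Z^iB_1$ and $Z^iB_2$.

Together, $I_j$ and $J_j$ cover $\omega$ and determine the phase of the long run. Hence $\Theta y_n(Z^iB_1)=\Theta y_n(Z^iB_2)$ for large $n$. But $y_n(Z^iB_1)$ and $y_n(Z^iB_2)$ are different orbits, as one sees by aligning their unique maximal $Q$-runs of length at least $3K$. This contradicts the injectivity of $\Theta$.
\end{proof}

After reversing time in $X$ if necessary, we may assume that the $I_j$ are of left type and the $J_j$ of right type.

Let $y\in Y(Q,K)$. For $a,b>0$, put
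$$
B_{a,b}=Z\alpha\,y_{[-a,b)}\,\alpha'Z\in\cB,
$$
where $\alpha,\alpha'$ are connectors of bounded length that depend only on the vertices they join. Place $B_{a,b}$ on $\Z$ so that $y_i$ is at position $i$. Place $\omega(B_{a,b})$ so that it starts where $B_{a,b}$ starts. Its left end is at $-a+O(K)$ and does not depend on $b$. By \eqref{eq:omega}, its right end is at $b+O(K)$ and does not depend on $a$. For $a,b\ge C_1K$ with $C_1$ large, let $f(a,b)$ be its symbol at position $0$.

This symbol can be read from $I_j$ with $j=a+O(K)$. So it is determined by the part of $B_{a,b}$ to the left of position $(\lambda-1)a+O(K)$. Since $\lambda<2$, a sufficiently large $C_1=C_1(\lambda)$ gives
$$
f(a,b+1)=f(a,b)\qquad\text{if }b\ge a-1.
$$
Using $J_j$ instead gives $f(a+1,b)=f(a,b)$ if $a\ge b-1$. By repeatedly shortening the longer side, we obtain $f(a,b)=f(C_1K,C_1K)$ for all $a,b\ge C_1K$.

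Let $F(y)_0$ be this common value, and put $F(y)_i=F(\sigma^iy)_0$. Then $F(y)$ agrees with $\omega(B_{a,b})$ on $[-a+C_1K,b-C_1K]$. In particular $F(y)\in X$, and (i) and (ii) hold.

For (iii), let $y$ be periodic with primitive closed path $\gamma$, and put $B_i=Z\alpha\gamma^i\alpha'Z$. For each word $u$, (S1) and locality give
$$
N_u(\Theta y_n(B_i))=iN_u(\Theta\gamma)+nN_u(Q')+O(1)
$$
for large $i$ and $n$. Our description of $\omega(B_i)$ gives the same formula with $\Theta\gamma$ replaced by the closed path $F(y)_{[0,|\gamma|)}$, provided $n$ is large in terms of $i$. These two closed paths therefore have the same word counts, and so represent the same orbit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:comb}}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Fix $Q_0\in\cP(Y)$. Let $Y_0$ be the set of points asymptotic to $Q_0$ in both directions, and fix $y^1\in Y_0\setminus Q_0$. Consider the maps $F=F_{Q,K}$ of Proposition~\ref{prop:block}, with $Q\ne Q_0$ and $K$ so large that $y^1\in Y(Q,K)$.

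\medskip\noindent
{\it Claim.} After composing each $F$ with a power of $\sigma$, and reversing time in $X$ if necessary, all these maps commute with $\sigma$, and any two agree at the points of $Y_0$ where both are defined. For large $K$, the symbol $F(y)_0$ then depends only on $y_{[-3C_1K,3C_1K]}$.

\begin{proof}[Proof of the claim]
Let $F$ and $\tilde F$ be defined at $y\in Y_0\setminus Q_0$. Close $y$ up through a very long $Q_0$-run. The resulting periodic orbit lies in both domains. Its two images coincide, and differ from $\Theta Q_0$. Letting the length of the run tend to infinity shows that $F(y)$ and $\tilde F(y)$ lie on the same orbit, which is homoclinic to $\Theta Q_0$ and not periodic.

Let $y^2$ consist of two distant copies of $y^1$ joined along $Q_0$. Then $F(y^1)$ and $F(y^2)$ lie on different orbits. Join $y^1$ to $y^2$ by a still longer $Q_0$-run. The image of this point shows $F(y^1)$ and $F(y^2)$ in the same order if $F\sigma=\sigma F$, and in the opposite order otherwise. Hence $F$ and $\tilde F$ have the same orientation, which we may assume positive.

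Normalize the maps so that $F(y^1)$ is the same point $x^1$ for all of them. Given $y$ as above, form $z$ by placing a copy of $y^1$ far to the left of $y$. The points $F(z)$ and $\tilde F(z)$ are translates of each other, and they first leave $\Theta Q_0$ at the same position. So they are equal. Moving the copy to infinity gives $F(y)=\tilde F(y)$. The same holds on $Q_0$ by continuity.

The normalization moves the window of $F$ by some integer $t$. Fix an interval on which $x^1$ is not a $\Theta Q_0$-run. The windows that determine $x^1$ on this interval cannot all lie in one of the two periodic tails of $y^1$. Hence $|t|\le C_1K+C$, which proves the last assertion.
\end{proof}

The normalized maps thus define a single map $\pi_0:Y_0\to X$. For $y\in Y$, let $y^{(n)}\in Y_0$ be obtained from $y_{[-n,n]}$ by attaching fixed connectors and tails in $Q_0$.

Choose $6C_1+2$ distinct orbits $Q_i\ne Q_0$, and put $K=\lfloor n/(3C_1)\rfloor$. If $y^{(n)}$ or $y^{(n+1)}$ has a $Q_i$-run of length $K$, then $y_{[-n,n]}$ has one of length $K-C$. Runs of different $Q_i$ have bounded overlap. So there is $n_0$, independent of $y$, such that for $n\ge n_0$ this happens for at most $6C_1+1$ indices. For a remaining index, both points lie in $Y(Q_i,K)$ and agree on the window of $F_{Q_i,K}$. Therefore
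$$
\pi_0(y^{(n)})_0=\pi_0(y^{(n+1)})_0\qquad\text{for all }n\ge n_0.
$$

Define a block map by $\pi(y)_0=\pi_0(y^{(n_0)})_0$ and $\pi(y)_i=\pi(\sigma^iy)_0$. If $y$ is periodic, then $y$ and all the $y^{(n)}$ lie in one set $Y(Q,K)$, so $\pi(y)_0=F_{Q,K}(y)_0$. Thus $\pi$ induces $\Theta$. Since $\Theta$ preserves periods, $\pi$ is a bijection between periodic points. By their density, $\pi(Y)=X$.

Finally, $\{(y,y'):\pi y=\pi y'\}$ is a shift of finite type, possibly not transitive, all of whose periodic points are diagonal. If it had an off-diagonal point, it would have one that is eventually periodic, and hence eventually diagonal, in both directions. Closing this point up along the diagonal would give an off-diagonal periodic point. So $\pi$ is injective.
\end{proof}

\section{The low temperature expansion}\label{sec:low}

\subsection{Cluster coefficients}

Keep the notation of Section~\ref{sec:prelim}, and put $\ell_R(w)=|w|/p+R$. Define signed weights on $\cM_R$ by
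$$
\tau_R(m):=\sum_{\substack{(w_1,\dots,w_k)\in\cH_R^k\\ w_1+\dots+w_k=m}}\frac{(-1)^{k-1}}{k}\binom{\ell_R(w_1)+\dots+\ell_R(w_k)-1}{k-1}.
$$
We regard $\tau_R$ as a locally finite signed measure on $\cM$. It does not depend on any potential. For $w\in\cH_R$,
\begin{equation}\label{eq:tau}
\tau_R(w)=1,\qquad\tau_R(w+w)=\tfrac12-R-|w|/p.
\end{equation}

Take commuting variables $x_w$, graded by $\delta$, and put
$$
\Xi_R(z)=\sum_{w\in\cH_R}x_wz^{\ell_R(w)}.
$$
The equation $z+\Xi_R(z)=1$ has a unique formal solution with constant term one. Lagrange inversion, applied to $v=1-z=\Xi_R(1-v)$, gives
\begin{equation}\label{eq:lagr}
-\log z=\sum_{k\ge1}\frac1k[v^{k-1}]\frac{\Xi_R(1-v)^k}{1-v}=\sum_{m\in\cM_R}\tau_R(m)x^m.
\end{equation}

\begin{lemma}\label{lem:tau}
We have $(\cut_R)_*\tau_{R+1}=\tau_R$ and $|\tau_R|(\{\delta=j\})\le(CR)^{2j}$.
\end{lemma}

\begin{proof}
Each word of $\cH_{R+1}$ has a unique expression $w_1\zero^Rw_2\cdots\zero^Rw_i$ with all pieces in $\cH_R$. So the substitution $x_w\mapsto x^{\cut_Rw}$ turns $\Xi_{R+1}$ into $z\Xi_R/(1-\Xi_R)$. It therefore turns $z+\Xi_{R+1}=1$ into an equation equivalent to $z+\Xi_R=1$. The first assertion follows from \eqref{eq:lagr}.

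A tuple with $j$ defects has $k\le j$ and $k\le\sum_i\ell_R(w_i)\le CRj$. Its binomial coefficient lies between $0$ and $(CRj)^{k-1}/(k-1)!\le(CR)^je^j$. Now use \eqref{eq:count}.
\end{proof}

A compact open set $V\subset\cM$ is a finite union of fibers of some $\cut_R$. So $\tau_R(V)$ is constant for large $R$. Denote this value by $\tau(V)$.

\subsection{The distribution determined by the pressure}

\begin{proposition}\label{prop:exp}
Let $\varphi\in C^r(X)$ be locked at $O$. Then
$$
T_\varphi(g):=\lim_{R\to\infty}\int g\circ a_\varphi\,d\tau_R,\qquad g\in C_c^\infty(\R),
$$
defines a distribution supported in $S_\varphi$. If $A>0$ and $\chi\in C_c^\infty(\R)$ equals one on $[0,A+1]$, then, as $t\to+\infty$,
$$
p\bigl(P(t\varphi)-t\beta_\varphi\bigr)=T_\varphi\bigl(\chi(s)e^{-ts}\bigr)+O(e^{-At}).
$$
\end{proposition}

\begin{proof}
Write $a=a_\varphi$ and $\beta=\beta_\varphi$. By Lemma~\ref{lem:tau}, consecutive integrals in the definition differ by
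$$
\int(g\circ a-g\circ a\circ\cut_R)\,d\tau_{R+1}.
$$
By \eqref{eq:lock}, only elements with boundedly many defects contribute. So \eqref{eq:cut} and Lemma~\ref{lem:tau} show that the limit exists and that
\begin{equation}\label{eq:rate}
\Bigl|T_\varphi(g)-\int g\circ a\,d\tau_R\Bigr|\le CR^C\theta^{pR}\sup_{s\ge0}|g'(s)|,
\end{equation}
where $C$ is uniform for $g$ supported in a fixed compact set. This proves the first assertion.

Now let $t$ be large and $R=\lceil t^2\rceil$. Substitute $x_w=e^{-ta(w)}$ in $\Xi_R$. By \eqref{eq:count} and \eqref{eq:lock}, $\Xi_R$ is analytic near $(0,1]$ and increasing there. Let $z\in(0,1)$ solve $z+\Xi_R(z)=1$.

By transitivity and bounded distortion, $P(t\varphi)-t\beta$ is the upper exponential growth rate of $\sum_\gamma e^{t\la\varphi-\beta,\gamma\ra}$, where $\gamma$ ranges over the closed paths at $o$ of length $n$ that end in $\zero^R$. Apart from finitely many powers of $\zero$, these paths are exactly the concatenations of the blocks $\zero$ and $w\zero^R$ with $w\in\cH_R$, and the factorization is unique.

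Replace each weight by $e^{-ta(\cut_R[\gamma])}$. By \eqref{eq:cut2}, this changes the growth rate by at most $CtR\theta^{pR}$. If length $n$ is recorded by $\zeta^{n/p}$, the new weights have generating function $(1-\zeta-\Xi_R(\zeta))^{-1}$. Hence
\begin{equation}\label{eq:renewal}
p\bigl(P(t\varphi)-t\beta\bigr)=-\log z+O(tR\theta^{pR}).
\end{equation}

Multiply all the $x_w$ by a parameter in $[0,1]$. The root is a real analytic function of this parameter. By Lemma~\ref{lem:tau} and \eqref{eq:lock}, the series \eqref{eq:lagr} has radius of convergence greater than one in the parameter. Therefore $-\log z=\int e^{-ta}\,d\tau_R$. Inserting the factor $\chi\circ a$ changes this integral by at most
$$
C\sum_{j\ge1}(CR)^{2j}e^{-t\max\{\kappa j,\,A+1\}}=O(e^{-At}).
$$
Since $R\ge t^2$, the errors in \eqref{eq:rate} and \eqref{eq:renewal} are also $O(e^{-At})$.
\end{proof}

\begin{proposition}\label{prop:inv}
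Let $\varphi\in C^r(X)$ and $\psi\in C^r(Y)$ be locked at orbits of periods $p$ and $p'$. If they have the same pressure function, then
$$
\htop(X)=\htop(Y),\qquad\beta_\varphi=\beta_\psi,\qquad T_\varphi/p=T_\psi/p',\qquad S_\varphi=S_\psi.
$$
\end{proposition}

\begin{proof}
The entropy is the value of the pressure function at $0$, and $\beta$ is its asymptotic slope.

Let $D=\chi\cdot(T_\varphi/p-T_\psi/p')$. By Proposition~\ref{prop:exp}, its Laplace transform is $O(e^{-At})$. The same holds for the convolution $g$ of $D$ with a smooth bump supported in $[0,\eps]$. The entire function
$$
\zeta\longmapsto\int_{-\infty}^Ag(s)e^{\zeta(A-s)}\,ds
$$
has exponential type, and is bounded on $\operatorname{Re}\zeta\le0$ and on the positive real axis. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants, it is constant. It tends to $0$ as $\zeta\to-\infty$, so $g=0$ on $(-\infty,A)$. Letting $\eps\to0$ and $A\to\infty$ gives $T_\varphi/p=T_\psi/p'$.

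It remains to show that the support of $T_\varphi$ generates $S_\varphi$. Since $S_\varphi\subset[\kappa,\infty)$, it is generated by those elements $s$ that are not sums of two of its elements. For such an $s$, the fiber $a_\varphi^{-1}(s)$ is a compact subset of $\cH$, hence finite and open. By properness, $s$ is isolated in $S_\varphi$. By \eqref{eq:tau}, $T_\varphi$ has an atom of mass $\#a_\varphi^{-1}(s)>0$ at $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\varphi_0$ be locked at $O$. The set of $s$ for which $\varphi_s$ is cohomologous to $\varphi_0$ is closed, by Liv\v sic's theorem. Let $s_0$ belong to it. Then $\varphi_s$ is locked at $O$ for all $s$ in an interval around $s_0$.

On this interval, Proposition~\ref{prop:inv} gives $\beta_{\varphi_s}=\beta_{\varphi_0}$ and $a_{\varphi_s}(w)\in S_{\varphi_0}$ for every $w\in\cH$. A continuous function from an interval to a countable subset of $\R$ is constant. So $a_{\varphi_s}=a_{\varphi_0}$, and $\varphi_s$ is cohomologous to $\varphi_0$. The set is therefore also open, and equals $[0,1]$.
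\end{proof}

\section{Rigidity of typical potentials}\label{sec:typical}

\subsection{Diophantine conditions}

Put $b_k=\theta^k/k^2$. For $w\in\cH$, with $n=|w|$ and $R=n^3$, define the set of near resonances
$$
\mathcal E(w):=\bigl\{m\in\cM_R\setminus\{w+w\}:\ \delta(m)\le n^2,\ |a_\varphi(m)-2a_\varphi(w)|\le n^6\theta^{pR}\bigr\}.
$$

\begin{definition}\label{def:typical}
A potential $\varphi\in C^r(X)$ is \emph{Diophantine at $O$} if the following hold.
\begin{itemize}
\item[(D1)] The map $a_\varphi$ is injective on $\cM$.
\item[(D2)] $\mathcal E(w)\subset\cH$ for all but finitely many $w$, and $\#\mathcal E(w)=o(|w|)$ as $|w|\to\infty$.
\item[(D3)] For every $\eps>0$ there is $C_\eps$ with the following property. If $c=w_1+w_2-w_3-w_4$ with $w_i\in\cH\cup\{0\}$ of length at most $n$, and $u$ is a defective word with $N_u(c)\ne0$, then
$$
|a_\varphi(c)|\ge C_\eps^{-1}b_{|u|}e^{-(4h+\eps)n}.
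$$
\end{itemize}
Let $\cN^r(X)$ be the set of potentials that fail to be Diophantine at some periodic orbit.
\end{definition}

\begin{proposition}\label{prop:shy}
For every $r>0$, the set $\cN^r(X)$ is shy.
\end{proposition}

\begin{proof}
The conditions involve countably many continuous functionals, so the set is Borel. Let $1_u$ be the indicator of the cylinder of $u$, centered at the origin. Let the $\xi_u$ be independent and uniform on $[-1,1]$. The map $\xi\mapsto\sum_ub_{|u|}\xi_u1_u$ is continuous from the product of these intervals to $C^r(X)$, so its law has compact support.

Fix $\varphi_0$ and $O$. Since there are countably many periodic orbits, it suffices to show that
$$
\varphi=\varphi_0+\sum_ub_{|u|}\xi_u1_u
$$
is almost surely Diophantine at $O$. Passing to the presentation adapted to $O$ changes word lengths by a constant, which affects only the constants below.

For defective $u$, the coefficient of $\xi_u$ in $a_\varphi(c)$ is $-b_{|u|}N_u(c)$. Hence, even conditionally on all the other variables,
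\begin{equation}\label{eq:small}
\mathbb P\bigl(|a_\varphi(c)|\le\eta\bigr)\le C\eta/b_{|u|}\qquad\text{if }N_u(c)\ne0.
\end{equation}
Since the $N_u$ separate $\cM$, (D1) holds almost surely.

In (D3), there are $O(e^{4hn})$ choices of $c$ for each $n$. As $b_k$ is decreasing, it suffices to consider a shortest $u$ with $N_u(c)\ne0$. So (D3) follows from \eqref{eq:small} and the Borel--Cantelli lemma.

For (D2), consider first the candidates $m$ with $\cut_nm\ne w+w$. If $\delta(m)\ne2\delta(w)$, then some single defect $u$ has $N_u(m-2w)\ne0$. Otherwise $u=\zero^nw\zero^n$ has this property, by \eqref{eq:mult}. So
$$
\mathbb P(m\in\mathcal E(w))\le e^{Cn}\theta^{pn^3}.
$$
By \eqref{eq:count}, there are at most $e^{Cn^2\log n}$ pairs $(w,m)$ with $|w|=n\ge2$. Almost surely, only finitely many of these events occur.

The remaining candidates are the words $w\zero^jw\in\cH$ with $n\le j<R$. Put
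$$
\Delta_j=a_\varphi(w\zero^jw)-2a_\varphi(w).
$$
By (S1), $\Delta_j$ does not depend on the $\xi_u$ with $|u|\le pj$. Let $u_j$ be the subword of $w\zero^jw$ from the last defect of the first copy of $w$ to the first defect of the second. Then $|u_j|\le p(j+2)$ and $N_{u_j}(w\zero^jw-2w)=1$.

Fix $\eps>0$, and let $j_1<\dots<j_l\le R-\eps n$ differ pairwise by at least two. Then $\Delta_{j_{i'}}$ does not depend on $\xi_{u_{j_i}}$ for $i'>i$. Integrating successively over $\xi_{u_{j_1}},\dots,\xi_{u_{j_l}}$ and using \eqref{eq:small}, we get
$$
\mathbb P\bigl(w\zero^{j_i}w\in\mathcal E(w)\text{ for all }i\bigr)\le\bigl(Cn^{12}\theta^{p\eps n}\bigr)^l.
$$
There are $O(n^{3l}e^{hn})$ choices of $w$ and the indices. For a large fixed $l=l(\eps)$, the total probability is summable in $n$. So almost surely $\#\mathcal E(w)\le\eps n+2l+1$ for all long $w$. This proves (D2).
\end{proof}

\subsection{Recovering homoclinic orbits and their lengths}

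In this subsection and the next, let $\varphi\in\cG^r(X)$ and $\psi\in\cG^r(Y)$ have the same pressure function. Let $O_X$ and $O_Y$ be the orbits at which they are locked. By Proposition~\ref{prop:inv}, they share the values of $h$, $\theta$ and $\beta$, and the semigroup $S$.

By (D1) and properness, both action maps are homeomorphisms onto $S$. Therefore
$$
\Theta:=a_\varphi^{-1}\circ a_\psi:\cM(Y)\longrightarrow\cM(X)
$$
is a homeomorphism and a semigroup isomorphism. In particular, it maps $\cH(Y)$ onto $\cH(X)$.

Both distributions have mass one at the action of a homoclinic word. So $O_X$ and $O_Y$ have the same period $p$, and $T_\varphi=T_\psi$. The indicator of a compact open set $V\subset\cM(Y)$ has the form $g\circ a_\psi$ with $g\in C_c^\infty(\R)$. Hence
\begin{equation}\label{eq:taupres}
\tau(\Theta V)=T_\varphi(g)=T_\psi(g)=\tau(V).
\end{equation}

\begin{lemma}\label{lem:length}
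For every $\eps>0$ there is $C_\eps$ such that $|\Theta v|\le(1+\eps)|v|+C_\eps$ for all $v\in\cH(Y)$.
\end{lemma}

\begin{proof}
Put $w=\Theta v$, $n=|w|$ and $R=n^3$. We may assume that $n$ is large and that $|v|<n$. By (D2), $\mathcal E(w)$ is a finite subset of $\cH(X)$. Consider the compact open sets
$$
V=\cut_R^{-1}(v+v),\qquad U=\cut_R^{-1}(w+w)\cup\mathcal E(w).
$$

We claim that $\Theta V\subset U$. Let $m\in\Theta V$. By \eqref{eq:cut} on $Y$,
$$
|a_\varphi(m)-2a_\varphi(w)|\le Cn^4\theta^{pR}.
$$
Since $a_\varphi(w)\le Cn$, \eqref{eq:lock} gives $\delta(m)\le n^2$. By \eqref{eq:cut} on $X$, the element $\cut_Rm$ is then either $w+w$ or in $\mathcal E(w)$. In the second case it is a single word, so nothing was cut and $m\in\mathcal E(w)$. This proves the claim.

The only element of $U$ outside $\cH(X)$ is $w+w$, and it lies in $\Theta V$. So $U\setminus\Theta V$ is a compact, hence finite, subset of $\cH(X)$, and has nonnegative $\tau$-mass. By \eqref{eq:tau} and \eqref{eq:taupres},
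$$
\tfrac12-R-|v|/p=\tau(V)\le\tau(U)=\tfrac12-R-n/p+\#\mathcal E(w).
$$
Thus $n\le|v|+o(n)$, by (D2).
\end{proof}

\subsection{Recovering word counts}

\begin{proposition}\label{prop:local}
Let $r>4$ and $\lambda>r/(r-4)$. There is a $\lambda$-local bijection $\Theta:\cP(Y)\to\cP(X)$ such that $\la\varphi,\Theta y\ra=\la\psi,y\ra$ for every $y\in\cP(Y)$.
\end{proposition}

\begin{proof}
{\it Step 1: homoclinic words.}
Let $M$ be a word of $Y$ of length $n$, and let $u$ be a defective word of $X$ with $|u|\le n$ and $N_u(\Theta c(M))\ne0$. By Lemma~\ref{lem:length}, the four terms of $\Theta c(M)$ have length at most $(1+\eps)n+C$. Combining (D3) for $\varphi$ with \eqref{eq:rect} for $\psi$ gives
$$
C^{-1}n^{-2}\theta^{|u|}e^{-(4h+\eps)(1+\eps)n}\le|a_\varphi(\Theta c(M))|=|a_\psi(c(M))|\le Cn^2\theta^n.
$$
Since $\theta=e^{-rh}$, a small choice of $\eps$ yields $n\le\lambda|u|+C$. So $N_u(\Theta c(M))=0$ whenever $|M|>|u|^+$, for a suitable constant in $k^+=\lceil\lambda k+C\rceil$. Lemma~\ref{lem:tel} now provides integers $G_u(u')$ with
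\begin{equation}\label{eq:G}
N_u(\Theta v)=\sum_{u'}G_u(u')N_{u'}(v)\qquad\text{for all }v\in\cH(Y),
\end{equation}
where $u'$ ranges over the defective words of length $|u|^+$. By symmetry, the same kind of formula holds for $\Theta^{-1}$.

\medskip\noindent
{\it Step 2: periodic orbits.}
Let $\mathcal C(X)$ be the free commutative monoid on $\cH(X)\cup(\cP(X)\setminus\{O_X\})$. Word counts identify it with the set of functions $\nu$ from defective words to $\Z_{\ge0}$ such that
$$
\nu(u)=\sum_e\nu(eu)=\sum_e\nu(ue).
$$
Indeed, such a function defines an invariant integer-valued measure on $X\setminus O_X$ that is finite on $\{x_0\text{ is a defect}\}$. On that set it is a finite sum of point masses. Every orbit in $X\setminus O_X$ meets the set, and an orbit that meets it in finitely many points is periodic or homoclinic to $O_X$.

Let $y\ne O_Y$ be a periodic orbit with primitive closed path $\gamma$, and put $v_i=[\gamma^i]$. By \eqref{eq:wind} and \eqref{eq:G},
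\begin{equation}\label{eq:lim}
\sum_{u'}G_u(u')N_{u'}(y)=\lim_{i\to\infty}\frac1iN_u(\Theta v_i).
\end{equation}
The left side is an integer. The right side is nonnegative and satisfies the relations above. So \eqref{eq:lim} defines an element $\Theta y\in\mathcal C(X)$.

We obtain a homomorphism $\Theta:\mathcal C(Y)\to\mathcal C(X)$ satisfying \eqref{eq:G}. The same construction applies to $\Theta^{-1}$. The two systems of formulas are mutually inverse on homoclinic words, and hence, by \eqref{eq:wind}, on periodic orbits. So $\Theta$ is an isomorphism of free commutative monoids, and is a bijection on generators. Since it matches homoclinic words, it also matches periodic orbits. Put $\Theta O_Y=O_X$.

\medskip\noindent
{\it Step 3: periods and locality.}
Let $y\ne O_Y$, and choose $k$ larger than the length of every $O_X$-run in $\Theta y$. Sum \eqref{eq:lim} over the defective words of length $k$. The left side becomes $|\Theta y|$. A homoclinic word $w$ has at most $|w|+k$ occurrences of such words, so Lemma~\ref{lem:length} gives $|\Theta y|\le|y|$. By symmetry, $\Theta$ preserves periods.

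Suppose that $c\in\Z\cP(Y)$ and $c\equiv_{k^+}0$. By \eqref{eq:G}, $N_u(\Theta c)=0$ for every defective $u$ of length $k$. The counts of words of length $k$ in $\Theta c$ thus form a circulation supported on the simple cycle $O_X$, so they are constant along it. Their sum is the total period of $\Theta c$, which equals that of $c$ and is zero. Hence $\Theta c\equiv_k0$. The same argument applies to $\Theta^{-1}$.

\medskip\noindent
{\it Step 4: periodic sums.}
By Lemma~\ref{lem:tel}, each $a_{\varphi_k}$ is a finite linear combination of the $N_u$. So \eqref{eq:wind} and \eqref{eq:lim} give
$$
\lim_{i\to\infty}\frac1ia_{\varphi_k}(\Theta v_i)=-\la\varphi_k-\beta_{\varphi_k},\Theta y\ra.
$$
By \eqref{eq:basic} and Lemma~\ref{lem:length}, the terms on the left are bounded by $Ck\theta^k$, uniformly in $i$. We may therefore sum over $k$. Since $a_\varphi(\Theta v_i)=a_\psi(v_i)$, we obtain $\la\varphi-\beta,\Theta y\ra=\la\psi-\beta,y\ra$. This also holds for $y=O_Y$. As periods are preserved, the proof is complete.
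\end{proof}

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The set $\cN^r(X)$ is shy by Proposition~\ref{prop:shy}. Conditions (i) and (ii) are equivalent by duality, and (iii) implies (ii) by the variational principle.

Assume (ii). Since $r>8$, we can choose $\lambda$ with $r/(r-4)<\lambda<2$. By Proposition~\ref{prop:local} and Theorem~\ref{thm:comb}, there is a flip conjugacy $\pi:Y\to X$ such that $\la\varphi\circ\pi,y\ra=\la\psi,y\ra$ for every periodic orbit $y$. Liv\v sic's theorem gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The sets $\cG^r$ are invariant under adding constants, so we may assume that $P(\varphi)=P(\psi)=0$. By the Gibbs property, the local entropy spectra are then $\alpha\mapsto E_\varphi(-\alpha)$ and $\alpha\mapsto E_\psi(-\alpha)$. Theorem~\ref{thm:A} gives a flip conjugacy that identifies the potentials up to cohomology. It therefore identifies their unique equilibrium states.
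\end{proof}

\section{Non-rigidity with loss of regularity}\label{sec:non}

\subsection{Small displacements by automorphisms}

Let $\mathcal V$ be the quotient of $C^{r/30}(X)$ by the closed subspace of functions whose periodic sums all vanish. It is a Banach space whose elements are cohomology classes.

\begin{lemma}\label{lem:swap}
Suppose that $\varphi\in C^r(X)$ is not cohomologous to a locally constant function. Then there are automorphisms $g$ of $(X,\sigma)$ for which $\varphi\circ g-\varphi$ is nonzero and arbitrarily small in $\mathcal V$.
\end{lemma}

\begin{proof}
Fix any periodic orbit $O$ and a letter $\one\ne\zero$. Suppose that $a_\varphi(c(M))=0$ for all long $M$. By Lemma~\ref{lem:tel}, $a_\varphi=a_f$ for a locally constant $f$ vanishing on $O$. Then $\varphi$ is cohomologous to $f+\beta_\varphi$, contrary to assumption. So there are arbitrarily long words $M$ with
$$
\eta:=|a_\varphi(c(M))|>0.
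$$

Write $c(M)=[\gamma_1]+[\gamma_2]-[\gamma_3]-[\gamma_4]$, where the $\gamma_i$ are the four completed closed paths at $o$. Then $|\gamma_1|+|\gamma_2|=|\gamma_3|+|\gamma_4|$. Choose $L=pn$ with $\theta^L\le\eta^2<\theta^{L-p}$. By \eqref{eq:rect}, $L\ge|\gamma_i|$ for all $i$ when $M$ is long. Put
$$
W=\one\,\zero^{6n}\one\,\zero^n\gamma_1\zero^n\gamma_2\zero^n\one,\qquad
W'=\one\,\zero^{6n}\one\,\zero^n\gamma_3\zero^n\gamma_4\zero^n\one.
$$
These words have the same length, which is at most $12L$. Each contains $\zero^{6n}$ only at the displayed place. So occurrences of them at different positions overlap in at most an end letter $\one$. Exchanging all occurrences of $W$ and $W'$ therefore defines an involutive automorphism $g$.

For $k\le L$, a window of length $k$ that contains a changed symbol lies inside one occurrence. Also $\la\varphi_k,W'-W\ra=a_{\varphi_k}(c(M))$, by (S1). Comparing periodic sums, we find that $\varphi\circ g-\varphi$ is cohomologous to
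$$
\eta'\,(1_W-1_{W'})+\sum_{k>L}(\varphi_k\circ g-\varphi_k),
\qquad \eta':=\sum_{k\le L}a_{\varphi_k}(c(M)).
$$
Both $\eta'$ and $\la\varphi,W'-W\ra$ equal $\pm\eta+O(L^2\theta^L)$, and $\eta$ is comparable to $\theta^{L/2}$.

The first term has range at most $12L$ and size $O(\theta^{L/2})$. The $k$th term of the series has range at most $25k$ and size $O(\theta^k)$. So the $C^{r/30}$ norm of the sum is at most
$$
C\theta^{L/2-12L/30}+C\sum_{k>L}\theta^{k-25k/30},
$$
which tends to zero as $|M|\to\infty$. On the other hand,
$$
\la\varphi\circ g-\varphi,W\ra=\la\varphi,W'-W\ra\ne0
$$
when $M$ is long.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Lemma~\ref{lem:swap} applies to $\varphi\circ g$ for every automorphism $g$. Hence the orbit of the class of $\varphi$ under the automorphism group has no isolated point in $\mathcal V$. Its closure is a nonempty perfect subset of a Banach space, and so contains a continuum of classes.

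For each $t$, the function $\psi\mapsto P(t\psi)$ is well defined and continuous on $\mathcal V$, and is constant on the orbit. So all classes in the closure have spectrum $E_\varphi$. Flip conjugacies of $X$ are block maps, up to time reversal, so there are only countably many. Each class is thus equivalent to at most countably many others, and the theorem follows.
\end{proof}

\end{document}
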